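\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\fbs}{\operatorname{fbs}}
\newcommand{\last}{\operatorname{last}}
\newcommand{\AND}{\mathrm{AND}}
\newcommand{\OR}{\mathrm{OR}}

\begin{document}
\title{Characterizing Quantum Query Complexity\\ with a Faulty Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine the quantum query complexity of every function $f$ when each oracle call is skipped, without notice, with probability $p$. Up to universal constants it equals $(Q(f)+p\,\tau(f))/(1-p)$. Here $Q(f)$ is the noiseless complexity, and $\tau(f)$ is the value of a linear program, which for total functions is the fractional block sensitivity at the all-zero input. The main step shows that once a single 1 of the input is known, any $q$-query algorithm can be run with $O(q)$ faulty queries, even if an adversary chooses which constant fraction to skip. The result supplies the adversary-type bound that Regev and Schiff asked for in 2008, in tight form. We apply it to show that AND, the balanced AND-OR function, connectivity and element distinctness keep their full quantum speedups.
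\end{abstract}

\section{Introduction}

In many computational problems, the main cost is access to the input. Call one such access a \textit{query}, and the device that answers it an \textit{oracle}. The bounded-error quantum query complexity $Q(f)$ of a function $f$ is well understood: it equals the adversary bound up to a constant factor (Reichardt, 2011; Lee et al., 2011).

This theory presumes that every query is carried out. Regev and Schiff (2008) study a \textit{faulty} oracle, also called a \textit{negligent} oracle. At each call it does nothing with probability $p$, and it does not report the failure. They show that computing the OR of $n$ bits then takes $\Omega(pn)$ queries, so the speedup of Grover (1996) disappears at any fixed $p>0$. They ask which speedups survive, and whether there is a general bound in the spirit of the adversary method. Write $Q_p(f)$ for the complexity in this model. For a total Boolean function and a fixed $p\in(0,1/2]$, the best general bounds so far are
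\[
Q_p(f)=\Omega\big(Q(f)+\fbs(f,0^n)\big)\quad\text{and}\quad Q_p(f)=O\big(Q(f)^3\log Q(f)\big),
\]
where $\fbs$ is fractional block sensitivity. They are due to Agarwal, Rao and Song (2026) and to Lolck, Man\v{c}inska and Paraashar (2024), respectively.

We close this gap. For every non-constant function, total or partial, and every $p\in[0,1)$,
\begin{equation}\label{eq:main}
Q_p(f)=\Theta\!\left(\frac{Q(f)+p\,\tau(f)}{1-p}\right),
\end{equation}
with universal constants. The quantity $\tau(f)$ is defined in (\ref{eq:tau}) below and equals $\fbs(f,0^n)$ whenever $0^n$ is a valid input. It measures the cost of locating a single 1 in the input. At a fixed fault rate, that task is the only source of more than a constant-factor loss.

To see the difficulty, suppose we already know a position $\ell$ with $x_\ell=1$. Call it a \textit{reference}. A query to the reference reveals whether the oracle worked on that call. But the part of the superposition that queries an unknown bit $x_i$ is not querying the reference, and in that part a skipped call looks exactly like $x_i=0$. So each useful query leaves errors in the record of faults. These errors depend on the input, and they destroy interference as they accumulate.

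Our solution has three ingredients. \textit{First}, we treat the fault patterns as a basis of a vector space, so that the inner products between runs on two inputs form an operator. One linear condition on such an operator lets us realize it with one faulty query. \textit{Second}, we use later queries to cancel the errors left by earlier ones. The total error then stays bounded in operator norm, while useful progress grows linearly. \textit{Third}, we absorb the remaining error into a short input-dependent vector. The algorithm cannot prepare this vector, but can omit it at little cost.

The resulting simulation needs no probabilistic model of the faults. It succeeds on \textit{every} pattern in which a given constant fraction of the calls is executed. It also reproduces the final state of the simulated algorithm, so it covers search and sampling problems.

Finally, we apply (\ref{eq:main}) to standard functions. At a fixed fault rate, AND has complexity $\Theta(\sqrt n)$ although OR has complexity $\Theta(n)$. The AND of $m$ ORs of $k$ bits has complexity $\Theta(k+\sqrt{mk})$. These settle two questions of Agarwal et al.\ (2026).

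\medskip\noindent\textbf{Roadmap.} Section \ref{sec:lit} compares our results with earlier work. Section \ref{sec:model} sets up the model and gives the simulation with a known reference. Section \ref{sec:adapt} treats other oracles. Section \ref{sec:two} finds a reference and establishes (\ref{eq:main}). Section \ref{sec:app} contains the applications. All proofs of lemmas and propositions are in the Appendix.

\section{Related Literature}\label{sec:lit}

Regev and Schiff (2008) prove their bound by comparing each run with the run on $0^n$, where faults have no effect. Agarwal et al.\ (2026) extend the argument to obtain $\Omega(\frac{p}{1-p}\fbs(f,0^n))$. Our lower bound is their argument, with a small change for domains that exclude $0^n$. Our contribution is the matching upper bound.

Agarwal et al.\ also observe that if the input is promised to list every bit next to its complement, then a flag qubit detects each fault exactly. This yields partial functions that keep their speedups. They leave open whether $Q_p(f)=\Omega(\fbs(f))$ for total functions, what the complexity of $\AND\circ\OR$ is, and which measure describes the model more sharply. We also record faults in flag qubits. In contrast with their setting, ours has no promise on the input, and the flags are unreliable.

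Lolck et al.\ (2024) replace each query separately by a long sequence of faulty ones. For $p\le1/2$ and an oracle with $d$-bit answers, a $q$-query algorithm becomes one with $O(q^3d^2\log q)$ queries. This preserves speedups that are better than cubic. In comparison, (\ref{eq:main}) gives at most $O(q+pq^2)$ queries for every function, with no dependence on $d$. With a reference we need only $O(q)$.

Other papers consider noise that reaches the queried index. Rosmanis (2023) proves a linear lower bound for search under dephasing, and Ambainis, Gily\'en and Kokainis (2026) do so for $\AND\circ\OR$. Shen and Choi (2026) correct independent noise on the query qubits, with an overhead that is a small power of the input length. Our results do not concern those models.

We borrow two tools from the noiseless theory. Describing an algorithm by the Gram matrices of its states goes back to Barnum, Saks and Szegedy (2003). Adding an input-dependent \textit{catalyst} vector and then omitting it is the method of Belovs and Yolcu (2023) and Belovs, Jeffery and Yolcu (2024). Here the Gram entries are operators on fault patterns, and the main work is to keep them under control. In quantum sensing, correlations in the noise are known to permit error correction (Layden and Cappellaro, 2018; see also Zhou et al., 2018). The reference plays a similar role. Those codes are built for known noise operators, whereas the noise operator here depends on the unknown input.

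\section{Model and Simulation}\label{sec:model}

The input is $x\in\{0,1\}^n$, and we set $x_0=0$. An algorithm acts on $\mathbb C^{n+1}\otimes\mathcal W$ for a finite-dimensional workspace $\mathcal W$. Let $\Pi_i$ project onto index $i\in\{0,\dots,n\}$, and let
\[
O_x=\sum_{i=0}^n(-1)^{x_i}\Pi_i .
\]
This is the usual oracle $\ket{i,c}\mapsto\ket{i,c\oplus x_i}$ with the target qubit written in the basis $\ket\pm=(\ket0\pm\ket1)/\sqrt2$. The target state $\ket+$ plays the role of index $0$.

A $T$-query algorithm consists of an initial state $\phi$, unitaries $U_1,\dots,U_T$ and a final projective measurement, none of which depends on $x$. Intermediate measurements and random choices are deferred as usual. A \textit{pattern} $b\in\{0,1\}^T$ lists which calls are executed. The final state is
\[
O_x^{b_T}U_T\cdots O_x^{b_1}U_1\phi .
\]
At \textit{fault rate} $p$, the $b_t$ are independent and $\Pr\{b_t=0\}=p$. For a non-constant $f:\mathcal D\to\mathcal Z$ with $\mathcal D\subseteq\{0,1\}^n$ and $\mathcal Z$ finite, $Q_p(f)$ is the least $T$ that allows error at most $1/3$ on every $x\in\mathcal D$. Thus $Q=Q_0$. Define
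\begin{equation}\label{eq:tau}
\tau(f)=\min\Big\{\sum_{i=1}^n w_i:\ z\in\mathcal Z,\ w\ge0,\ \sum_{i:x_i=1}w_i\ge1\text{ for all }x\in\mathcal D\text{ with }f(x)\ne z\Big\}.
\end{equation}
Then $1\le\tau(f)\le n$. If $0^n\in\mathcal D$, only $z=f(0^n)$ is feasible, and the dual program is the definition of $\fbs(f,0^n)$.

\subsection{Assumptions}

In this section the pattern is not random. We fix $\alpha\in(0,1]$ and impose two conditions:
\begin{align*}
&\text{(A1) the algorithm is given an index }\ell\text{ with }x_\ell=1;\\
&\text{(A2) the pattern }b\text{ contains at least }\alpha T\text{ ones.}
\end{align*}
Condition (A1) is removed in Section \ref{sec:two}. Condition (A2) allows the pattern to be chosen with full knowledge of the input and of the algorithm.

Let $F_t=(\mathbb C^2)^{\otimes t}$, with basis $\{\ket b:b\in\{0,1\}^t\}$, and let $F_0=\mathbb C$. An operator on $F_s$ acts on $F_t$, for $t>s$, by tensoring with the identity. Norms of operators are spectral norms. We use the matrices
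\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_2=\begin{pmatrix}0&-\ii\\ \ii&0\end{pmatrix},\qquad
\nu=\ket1\bra1+\frac{\ii}{2}\sigma_2=\begin{pmatrix}0&1/2\\-1/2&1\end{pmatrix}.
\]
The last one satisfies
\begin{equation}\label{eq:nu}
\bra0\nu\ket0=0\quad\text{and}\quad\bra-\nu\ket+=0 .
\end{equation}

\subsection{Recording one query}

Under (A1), an algorithm interested in $x_i$ can send three orthogonal subspaces to the indices $0$, $i$ and $\ell$. An executed call multiplies them by $1$, $(-1)^{x_i}$ and $-1$. We want this operation to flip a qubit that records the call, whatever the value of $x_i$. The encoding of that qubit may depend on $x_i$.

\begin{lemma}\label{lm:one}
Let $Y$ be an operator on $F_{t-1}\otimes\mathbb C^2$ with $\|Y\|\le1$ and $(I\otimes\bra-)Y(I\otimes\ket+)=0$. There are a finite-dimensional space $\mathcal A=\mathcal A_0\oplus\mathcal A_*\oplus\mathcal A_1$ and isometries $N_0,N_1:F_t\to\mathcal A$ such that $N_0^\dagger N_1=Y$ and
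\[
\big(I\oplus(-1)^aI\oplus(-I)\big)N_a=N_a(I\otimes\sigma_1)\qquad\text{for }a=0,1 .
\]
\end{lemma}

The lemma places no condition on the block $(I\otimes\bra+)Y(I\otimes\ket-)$. That block is what allows a query to make progress.

\subsection{An infeasible algorithm}

Let $\eta\in(0,1)$. Call operators $X_t,S_t$ on $F_t$, for $0\le t\le T$, an \textit{$\eta$-clock} if $X_0=S_0=0$ and:
\begin{align*}
&\text{(C1) }X_t=X_{t-1}\otimes I+C_t\otimes\nu\text{ for some operator }C_t\text{ on }F_{t-1},\text{ for }t\ge1;\\
&\text{(C2) }0\preceq S_t\preceq I\text{ and }\|X_t-S_{t-1}\otimes I\|\le\eta,\text{ for }t\ge1;\\
&\text{(C3) }\bra b S_{T-1}\otimes I\ket b\ge1-\eta\text{ for every }b\text{ that satisfies (A2).}
\end{align*}
The operator $S_t$ is the share of the computation that has been completed. Condition (C1) describes changes that queries can realize. Condition (C2) says that these changes track $S_t$ closely, and (C3) says that the computation finishes.

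\begin{proposition}\label{pn:sim}
Suppose an $\eta$-clock of length $T$ exists. Consider a noiseless algorithm with $q\ge1$ queries and final states $\psi_x$. There is a $T$-query algorithm whose final state, under (A1) and (A2), lies within distance $4\sqrt{q\eta}$ of $\psi_x\otimes g_b$. Here $g_b$ is a unit vector that does not depend on $x$, and the tensor product is identified with a fixed subspace.
\end{proposition}

The proof first builds an \textit{infeasible} algorithm, whose initial vector includes a catalyst that depends on $x$. The catalyst carries the difference $X_t-S_{t-1}$, and its squared norm is $2q\eta$. For each fixed pattern the evolution is unitary. Omitting the catalyst therefore costs $\sqrt{2q\eta}$ once, however long the computation is.

\subsection{Constructing a clock}

We need a clock of length $O(1/\eta)$. A constant $C_t$ does not work. The Hermitian part of $X_t$ then counts the executed calls, as desired, but the anti-Hermitian part is a sum of copies of $\sigma_2$ and its norm also grows linearly.

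We therefore feed the anti-Hermitian part back into the next step. Let $\gamma_t:\{0,1\}^{t-1}\to\{0,1\}$ indicate whether to attempt progress at time $t$, and view it as a diagonal operator on $F_{t-1}$. Starting from $K_0=0$, define
\begin{align}
K_t&=K_{t-1}\otimes\ket0\bra0+\tfrac12\gamma_t\otimes\sigma_2,\label{eq:K}\\
H_t&=\gamma_t\otimes\ket1\bra1+\tfrac12K_{t-1}\otimes\sigma_2.\label{eq:H}
\end{align}
Both are Hermitian. Expanding the product gives
\begin{equation}\label{eq:D}
D_t\equiv(\gamma_t-\ii K_{t-1})\otimes\nu=H_t+\ii(K_t-K_{t-1}).
\end{equation}
So $K_t$ is the accumulated error, and by (\ref{eq:K}) an executed call erases the earlier error. It remains to prevent growth during long runs of skipped calls. Let $\last(b)$ be the position of the last 1 in $b$, or $0$ if there is none.

\begin{lemma}\label{lm:K}
Let $r\ge1$ be an integer. If $\gamma_t(b)=0$ whenever $t-\last(b)>r$, then $\|K_t\|\le\sqrt r$ for all $t$.
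\end{lemma}

The sum of the $H_t$ need not be positive semidefinite, so it cannot serve as $S_t$. We instead use the $H_t$ to drive a slow rotation, and stop the rotation at half a turn.

\begin{proposition}\label{pn:clock}
For all $\alpha\in(0,1]$ and $\eta\in(0,1)$, there is an $\eta$-clock whose length satisfies $360\le\alpha^3\eta\,T\le600$.
\end{proposition}

Taking $\eta=\delta^2/(16q)$ in Propositions \ref{pn:sim} and \ref{pn:clock} gives the simulation.

\begin{proposition}\label{pn:robust}
Let $\alpha\in(0,1]$ and $\delta\in(0,1)$. For every noiseless $q$-query algorithm with final states $\psi_x$, there is an algorithm with $T=\Theta(q/(\alpha^3\delta^2))$ queries whose final state, under (A1) and (A2), lies within distance $\delta$ of $\psi_x\otimes g_b$. In particular, it reproduces the output distribution to within $\delta$ in total variation.
\end{proposition}

\subsection{Remarks about the simulation}

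\noindent\textbullet\quad\textbf{(The role of the reference.)} Proposition \ref{pn:robust} is consistent with the lower bound for OR, because finding a reference already solves that problem. It does show that the lower bound is fragile. If one marked item is known, a second one can be found with $O(\sqrt n)$ faulty queries.

\medskip\noindent\textbullet\quad\textbf{(Resources other than queries.)} The unitaries are obtained from equalities between Gram matrices. We make no claim about their gate complexity.

\section{Adaptation to Other Oracles}\label{sec:adapt}

Suppose first that $x_i\in\{0,1\}^d$, and that the oracle adds $x_i$ bitwise to a $d$-qubit target. In the Hadamard basis it multiplies $\ket{i,u}$ by $(-1)^{u\cdot x_i}$. This is the Boolean oracle for the string $\tilde x_{(i,u)}=u\cdot x_i \bmod 2$, and a skipped call is still the identity. So all our results apply to the induced partial function of $\tilde x$.

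Its value of $\tau$ is within a factor of two of (\ref{eq:tau}) with ``$x_i=1$'' replaced by ``$x_i\ne0$''. Indeed, feasible weights convert in the two directions by $\tilde w_{(i,u)}=2^{1-d}w_i$ and $w_i=\sum_u\tilde w_{(i,u)}$.

Next, return to bits and suppose that a position holding a 0 is known as well. That position can replace index $0$, so the target qubit can be kept in state $\ket-$. The oracles for $1^n$ and for the complement of $x$ then differ from those for $0^n$ and $x$ only by a global sign. Hence Proposition \ref{pn:robust} extends to \textit{two-sided} faults. Each call may answer according to $x$, its complement, $0^n$ or $1^n$, provided the first two cases make up a fraction $\alpha$ of the calls.

\section{Two-Step Algorithm and Its Optimality}\label{sec:two}

We now return to independent faults and drop (A1). Let $(z,w)$ attain the minimum $\tau=\tau(f)$ in (\ref{eq:tau}).

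\subsection{Finding a reference}

The first step runs amplitude amplification for short periods, with a random number of iterations as in Boyer et al.\ (1998).

\begin{lemma}\label{lm:find}
Let $p\le3/5$. There is an algorithm with $O(\sqrt\tau+p\tau)$ faulty queries that returns either ``none'' or an index $\ell$ with $x_\ell=1$. If $x\in\mathcal D$ and $f(x)\ne z$, it returns an index with probability at least $0.99$.
\end{lemma}

If this step returns ``none'', we output $z$. Otherwise (A1) holds, and the second step applies Proposition \ref{pn:robust} to an optimal noiseless algorithm.

\subsection{Matching lower bound}

The first inequality in the next lemma is the hybrid argument of Bennett et al.\ (1997). The second follows Regev and Schiff (2008) and Agarwal et al.\ (2026).

\begin{lemma}\label{lm:lower}
If $T$ queries suffice to compute $f$ at fault rate $p\in[0,1)$, then
\[
\tau(f)\le256\,T^2,\qquad p\,\tau(f)\le64(1-p)T,\qquad Q(f)=O\big((1-p)T\big).
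\]
\end{lemma}

Together these give our main result.

\begin{proposition}\label{pn:main}
There are universal constants $c,C>0$ such that, for every non-constant $f:\mathcal D\to\mathcal Z$ and every $p\in[0,1)$,
\[
c\,\frac{Q(f)+p\,\tau(f)}{1-p}\ \le\ Q_p(f)\ \le\ C\,\frac{Q(f)+p\,\tau(f)}{1-p}.
\]
\end{proposition}

Since $Q(f)$ is characterized by the adversary bound, $Q_p(f)$ is characterized by one semidefinite program and one linear program. Lemma \ref{lm:lower} at $p=0$ gives $\tau(f)\le256\,Q(f)^2$. Hence $Q_p(f)=O\big((Q(f)+pQ(f)^2)/(1-p)\big)$, and OR attains this bound.

\section{Application: Which Speedups Survive}\label{sec:app}

Table 1 evaluates Proposition \ref{pn:main} at a fixed $p\in(0,1)$. The noiseless values are from Beals et al.\ (2001) for symmetric functions, Ambainis (2002) and H{\o}yer, Mosca and de Wolf (2003) for two-level formulas, D\"urr et al.\ (2006) for connectivity in the adjacency-matrix model, and Aaronson and Shi (2004) and Ambainis (2007) for element distinctness over an alphabet of size at least $n^2$.

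\begin{center}
\textbf{Table 1: Query Complexity up to Constant Factors}

\medskip
\begin{tabular}{l|ccc}
\hline\hline
Function & $Q$ & $\tau$ & $Q_p$\\ \hline
$\OR_n$ & $\sqrt n$ & $n$ & $n$\\
$\AND_n$ & $\sqrt n$ & $1$ & $\sqrt n$\\
At least $k$ ones, $1\le k\le n/2$ & $\sqrt{kn}$ & $n/k$ & $n/k+\sqrt{kn}$\\
$\AND_m\circ\OR_k$ & $\sqrt{mk}$ & $k$ & $k+\sqrt{mk}$\\
$\OR_m\circ\AND_k$ & $\sqrt{mk}$ & $m$ & $m+\sqrt{mk}$\\
Connectivity, $v$ vertices & $v^{3/2}$ & $v$ & $v^{3/2}$\\
Element distinctness & $n^{2/3}$ & $1$ & $n^{2/3}$\\
\hline\hline
\end{tabular}
\end{center}

The values of $\tau$ are elementary. For threshold functions and connectivity, symmetry makes uniform weights optimal, which gives $n/k$ and $v/2$. For $\AND_m\circ\OR_k$, weight one on each bit of one block is feasible, and there are $k$ accepted inputs with disjoint supports. For $\OR_m\circ\AND_k$, weight one on one bit per block is feasible, and there are $m$ such inputs. For element distinctness, Section \ref{sec:adapt} applies, and one of the first two entries of a list of distinct elements is nonzero.

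The second row answers the question about total functions in the negative: $\fbs(\AND_n)=n$, yet $Q_p(\AND_n)=\Theta(\sqrt n)$. The fourth row determines the complexity of $\AND\circ\OR$ for all fan-ins. With $m=k=\sqrt n$ it is $\Theta(\sqrt n)$, the same as without faults.

\section{Conclusion}

This paper characterizes quantum query complexity with a faulty oracle, up to universal constants, for all functions and all fault rates. Apart from the factor $1/(1-p)$ lost to skipped calls, faults add only the cost of finding one nonzero input position. With that position known, every algorithm can be simulated with constant query overhead, even under adversarial faults. It remains open whether the simulation can also preserve gate complexity.

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}
Aaronson, S. and Y. Shi (2004). Quantum lower bounds for the collision and the element distinctness problems. \textit{J. ACM} 51(4).

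Agarwal, M., S. Rao, and F. Song (2026). Noisy quantum query complexity via fractional block sensitivity. arXiv:2610.00506.

Ambainis, A. (2002). Quantum lower bounds by quantum arguments. \textit{J. Comput. Syst. Sci.} 64(4).

Ambainis, A. (2007). Quantum walk algorithm for element distinctness. \textit{SIAM J. Comput.} 37(1).

Ambainis, A., A. Gily\'en, and M. Kokainis (2026). Tight bounds for hybrid quantum-classical query algorithms. arXiv:2610.06803.

Barnum, H., M. Saks, and M. Szegedy (2003). Quantum query complexity and semi-definite programming. \textit{CCC}.

Beals, R., H. Buhrman, R. Cleve, M. Mosca, and R. de Wolf (2001). Quantum lower bounds by polynomials. \textit{J. ACM} 48(4).

Belovs, A., S. Jeffery, and D. Yolcu (2024). Taming quantum time complexity. \textit{Quantum} 8. arXiv:2311.15873.

Belovs, A. and D. Yolcu (2023). One-way ticket to Las Vegas and the quantum adversary. arXiv:2301.02003.

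Bennett, C., E. Bernstein, G. Brassard, and U. Vazirani (1997). Strengths and weaknesses of quantum computing. \textit{SIAM J. Comput.} 26(5).

Boyer, M., G. Brassard, P. H{\o}yer, and A. Tapp (1998). Tight bounds on quantum searching. \textit{Fortschr. Phys.} 46.

D\"urr, C., M. Heiligman, P. H{\o}yer, and M. Mhalla (2006). Quantum query complexity of some graph problems. \textit{SIAM J. Comput.} 35(6).

Grover, L. (1996). A fast quantum mechanical algorithm for database search. \textit{STOC}.

H{\o}yer, P., M. Mosca, and R. de Wolf (2003). Quantum search on bounded-error inputs. \textit{ICALP}.

Layden, D. and P. Cappellaro (2018). Spatial noise filtering through error correction for quantum sensing. \textit{npj Quantum Inf.} 4.

Lee, T., R. Mittal, B. Reichardt, R. \v{S}palek, and M. Szegedy (2011). Quantum query complexity of state conversion. \textit{FOCS}.

Lolck, D. R., L. Man\v{c}inska, and M. Paraashar (2024). Quantum advantage with faulty oracle. arXiv:2411.04931.

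Regev, O. and L. Schiff (2008). Impossibility of a quantum speed-up with a faulty oracle. \textit{ICALP}. arXiv:1202.1027.

Reichardt, B. (2011). Reflections for quantum query algorithms. \textit{SODA}.

Rosmanis, A. (2023). Quantum search with noisy oracle. arXiv:2309.14944.

Shen, R. and S. Choi (2026). Oracle distillation. arXiv:2609.31596.

Zhou, S., M. Zhang, J. Preskill, and L. Jiang (2018). Achieving the Heisenberg limit in quantum metrology using quantum error correction. \textit{Nat. Commun.} 9.
\par}

\section*{Appendix}

\subsection*{A1. Proofs in Section \ref{sec:model}}

\begin{proof}[Proof of Lemma \ref{lm:one}]
Let $\mathcal A=F_t\oplus F_t$, $N_0\xi=(\xi,0)$ and $N_1\xi=(Y\xi,(I-Y^\dagger Y)^{1/2}\xi)$. These are isometries with $N_0^\dagger N_1=Y$. Put
\[
\mathcal A_0=N_1(F_{t-1}\otimes\ket+),\qquad\mathcal A_1=N_0(F_{t-1}\otimes\ket-).
\]
They are orthogonal by the condition on $Y$. Let $\mathcal A_*$ be the orthogonal complement of their sum.

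For $a=0$, the reflection in the lemma is $-1$ on $N_0(F_{t-1}\otimes\ket-)$ and $+1$ on its complement, which contains $N_0(F_{t-1}\otimes\ket+)$. For $a=1$, it is $+1$ on $N_1(F_{t-1}\otimes\ket+)$ and $-1$ on its complement, which contains $N_1(F_{t-1}\otimes\ket-)$. Since $\sigma_1\ket\pm=\pm\ket\pm$, both identities follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pn:sim}]
Throughout, $x$ and $y$ range over inputs whose $\ell$-th bit is 1.

\medskip\noindent\textbf{[The noiseless algorithm.]} Let $\mathcal H$ be its space, and let $\psi_{x,s}$ be its state just before query $s$. For $0\le i\le n$ define
\[
v_{x,i}=\sqrt2\,(\Pi_i\psi_{x,1},\dots,\Pi_i\psi_{x,q})\in\mathcal V\equiv\mathcal H^{\oplus q}.
\]
Then $\sum_i\|v_{x,i}\|^2=2q$. For $c,d\in\{0,1\}$, let $a^{cd}_{xy}$ be the sum of $\langle v_{x,i},v_{y,i}\rangle$ over all $i$ with $(x_i,y_i)=(c,d)$. We have $O_xO_y=I-2\sum_{i:x_i\ne y_i}\Pi_i$, and the other steps preserve inner products. Summing over the queries gives
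\begin{equation}\label{eq:gram0}
1-\langle\psi_x,\psi_y\rangle=a^{01}_{xy}+a^{10}_{xy}.
\end{equation}

\noindent\textbf{[The target states.]} Fix $1\le t\le T$, and let $Y_t=(S_{t-1}\otimes I-X_t)/\eta$. By (C1), (C2) and (\ref{eq:nu}), Lemma \ref{lm:one} applies to $Y_t$. Denote the resulting space by $\mathcal A^t$ and the isometries by $N_0^t,N_1^t$.

Let $\mathcal P=\mathbb C\ket\bot\oplus\mathcal H$, where $\ket\bot$ is a new unit vector. Define $M_x^t:F_{t-1}\to\mathcal P\otimes F_{t-1}$ by
\[
M_x^t\xi=\ket\bot\otimes(I-S_{t-1})^{1/2}\xi+\psi_x\otimes S_{t-1}^{1/2}\xi .
\]
Define a map from $F_t$ to $\mathcal E_t=(\mathcal P\otimes F_t)\oplus\bigoplus_{i=0}^n(\mathcal V\otimes\mathcal A^t)$ by
\begin{equation}\label{eq:Phi}
\Phi_x^t\xi=(M_x^t\otimes I)\xi\ \oplus\ \sqrt\eta\,\bigoplus_{i=0}^n v_{x,i}\otimes N^t_{x_i}\xi .
\end{equation}
The second part is the catalyst. For a unit vector $\xi$, its norm is $\sqrt{2q\eta}$.

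\medskip\noindent\textbf{[The queries.]} Assign an index to each piece of $\mathcal E_t$. The pieces $\mathcal P\otimes F_{t-1}\otimes\ket+$ and $\mathcal P\otimes F_{t-1}\otimes\ket-$ receive $0$ and $\ell$. In the $i$-th catalyst summand, $\mathcal V\otimes\mathcal A^t_0$, $\mathcal V\otimes\mathcal A^t_*$ and $\mathcal V\otimes\mathcal A^t_1$ receive $0$, $i$ and $\ell$.

For a large enough $\mathcal W$, every $\mathcal E_t$ embeds isometrically in the same space $\mathbb C^{n+1}\otimes\mathcal W$, with each piece placed at its index. These embeddings do not depend on $x$. On $\mathcal P\otimes F_t$, the oracle acts as $\sigma_1$ on the last qubit because $x_\ell=1$. On the $i$-th summand, it acts as the reflection of Lemma \ref{lm:one} with $a=x_i$. Therefore
\begin{equation}\label{eq:cov}
O_x\Phi_x^t=\Phi_x^t(I\otimes\sigma_1).
\end{equation}

\noindent\textbf{[The unitaries.]} By (\ref{eq:Phi}), (\ref{eq:gram0}) and the definition of $Y_t$,
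\begin{align*}
(\Phi_x^t)^\dagger\Phi_y^t
&=I-(a^{01}_{xy}+a^{10}_{xy})S_{t-1}\otimes I+\eta\big[(a^{00}_{xy}+a^{11}_{xy})I+a^{01}_{xy}Y_t+a^{10}_{xy}Y_t^\dagger\big]\\
&=\big(1+\eta a^{00}_{xy}+\eta a^{11}_{xy}\big)I-a^{01}_{xy}X_t-a^{10}_{xy}X_t^\dagger .
\end{align*}
By (C1) and (\ref{eq:nu}), $(I\otimes\bra0)X_t(I\otimes\ket0)=X_{t-1}$. So for $t\ge2$ the two families $\Phi_x^{t-1}\ket{b'}$ and $\Phi_x^t\ket{b',0}$, indexed by $x$ and $b'\in\{0,1\}^{t-1}$, have the same Gram matrix. Hence a single unitary $U_t$ maps the first family to the second. With (\ref{eq:cov}), this gives
\[
O_x^{c}\,U_t\,\Phi_x^{t-1}\ket{b'}=\Phi_x^t\ket{b',c}\qquad\text{for }c=0,1 .
\]
Take $U_1=I$. By (\ref{eq:cov}) and induction, the initial vector $\Phi_x^1\ket0$ evolves to $\Phi_x^T\ket b$ under every pattern $b$.

\medskip\noindent\textbf{[Omitting the catalyst.]} Since $S_0=0$, the vector $\Phi_x^1\ket0$ is $\ket\bot\otimes\ket0$ plus a catalyst. The actual algorithm starts from $\ket\bot\otimes\ket0$, which does not depend on $x$. By unitarity, its final state is within $\sqrt{2q\eta}$ of $\Phi_x^T\ket b$.

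Under (A2), $s\equiv\bra bS_{T-1}\otimes I\ket b\ge1-\eta$. Put $g_b=s^{-1/2}(S_{T-1}^{1/2}\otimes I)\ket b$. Then
\[
\|\Phi_x^T\ket b-\psi_x\otimes g_b\|^2=(1-s)+(1-\sqrt s)^2+2q\eta\le2\eta+2q\eta\le4q\eta .
\]
The total distance is at most $(2+\sqrt2)\sqrt{q\eta}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:K}]
Iterating (\ref{eq:K}) gives $K_t=\frac{\ii}{2}(A_t-A_t^\dagger)$, where
\[
A_t=\sum_{s=1}^t\gamma_s\otimes\ket1\bra0\otimes(\ket0\bra0)^{\otimes(t-s)} .
\]
The vector $A_t\ket b$ is a sum of distinct basis vectors. Each arises from $b$ by placing a 1 at a position $s$ with $\last(b)<s\le\last(b)+r$, so there are at most $r$ of them. Each also determines $b$: change its last 1 to 0. Thus the columns of $A_t$ have disjoint supports and norms at most $\sqrt r$. It follows that $\|K_t\|\le\|A_t\|\le\sqrt r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pn:clock}]
Set
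\[
r=\lceil2/\alpha\rceil,\qquad m=\lceil180/(\alpha^2\eta)\rceil,\qquad T=\lceil2(m+1)/\alpha\rceil,\qquad\theta=\pi/m .
\]
Then $r\le3/\alpha$ and $2m/\alpha\le T\le3m/\alpha$. This gives the stated bounds on $T$, and also
\begin{equation}\label{eq:par}
T\theta\ge2\pi,\qquad 2T\theta^2r\le\frac{18\pi^2}{\alpha^2m}\le\eta .
\end{equation}

\noindent\textbf{[Choosing $\gamma_t$.]} Write $b_{<t}=(b_1,\dots,b_{t-1})$. Call a 1 at position $t$ \textit{prompt} if $t-\last(b_{<t})\le r$. Let $\gamma_t(b_{<t})=1$ exactly when $t-\last(b_{<t})\le r$ and $b_{<t}$ has fewer than $m$ prompt ones. Then
\[
\Lambda_t(b)\equiv\sum_{s\le t}\gamma_s(b_{<s})b_s
\]
is the number of prompt ones up to time $t$, capped at $m$.

Every 1 that is not prompt directly follows $r$ zeros, so there are at most $T/r\le\alpha T/2$ such ones. Under (A2), $b$ therefore has at least $\alpha T/2\ge m+1$ prompt ones. Hence $\Lambda_{T-1}(b)=m$.

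By Lemma \ref{lm:K} and (\ref{eq:H}), $\|K_t\|\le\sqrt r$ and $\|H_t\|\le h\equiv\frac32\sqrt r$.

\medskip\noindent\textbf{[Defining the clock.]} Let $R_0=1$ and $X_0=0$, and put
\begin{gather*}
R_t=R_{t-1}e^{\ii\theta H_t},\qquad S_t=\tfrac14\big(2I-R_t-R_t^\dagger\big),\\
X_t=X_{t-1}-\tfrac{\ii\theta}{4}\big(R_{t-1}D_t-D_tR_{t-1}^\dagger\big).
\end{gather*}
Each $R_t$ is unitary, so $0\preceq S_t\preceq I$, and $S_0=0$. The operator $R_{t-1}$ does not act on qubit $t$, so (\ref{eq:D}) implies (C1). By the spectral theorem,
\begin{equation}\label{eq:R}
R_t-R_{t-1}=\ii\theta R_{t-1}H_t+E_t,\qquad\|E_t\|\le\tfrac12\theta^2h^2,\qquad\|R_t-R_{t-1}\|\le\theta h .
\end{equation}

\noindent\textbf{[Verifying (C2).]} Substitute (\ref{eq:D}) into the increments of $X_t$ and (\ref{eq:R}) into those of $S_t$. The terms containing $H_s$ cancel in the difference, which leaves
\[
X_t-S_t=\frac\theta4(B_t-B_t^\dagger)+\frac14\sum_{s=1}^t(E_s+E_s^\dagger),\qquad B_t\equiv\sum_{s=1}^tR_{s-1}(K_s-K_{s-1}).
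\]
Summation by parts gives $B_t=R_tK_t-\sum_{s=1}^t(R_s-R_{s-1})K_s$. Hence $\|B_t\|\le\sqrt r\,(1+T\theta h)$. Also $\|S_t-S_{t-1}\|\le\theta h/2$. Therefore
\begin{align*}
\|X_t-S_{t-1}\|&\le\tfrac12\theta\sqrt r\,(1+T\theta h)+\tfrac14T\theta^2h^2+\tfrac12\theta h\\
&=\tfrac54\theta\sqrt r+\tfrac{21}{16}T\theta^2r\ \le\ 2T\theta^2r\ \le\ \eta,
\end{align*}
where the last two steps use (\ref{eq:par}).

\medskip\noindent\textbf{[Verifying (C3).]} Fix $b$, and let $\rho_t$ be the diagonal entry of $R_t$ at $(b_1,\dots,b_t)$. The matrix $\sigma_2$ has zero diagonal, and $\gamma_t$ is diagonal. So (\ref{eq:H}) and (\ref{eq:R}) give
\[
\big|\rho_t-\rho_{t-1}\big(1+\ii\theta\gamma_t(b_{<t})b_t\big)\big|\le\tfrac12\theta^2h^2 .
\]
Since $|\rho_{t-1}|\le1$ and $|1+\ii\theta-e^{\ii\theta}|\le\theta^2/2$, induction yields
\[
|\rho_t-e^{\ii\theta\Lambda_t(b)}|\le\tfrac12t\theta^2(h^2+1)\le2T\theta^2r\le\eta .
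\]
Under (A2), $\theta\Lambda_{T-1}(b)=\pi$. Hence $\bra bS_{T-1}\otimes I\ket b=(1-\operatorname{Re}\rho_{T-1})/2\ge1-\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pn:robust}]
Apply Propositions \ref{pn:sim} and \ref{pn:clock} with $\eta=\delta^2/(16q)$. At the end, perform the original measurement on the subspace $\mathcal H\otimes F_T$, and give an arbitrary output on its complement. Unit vectors at distance $\delta$ have trace distance at most $\delta$, which bounds the total variation distance.
\end{proof}

\subsection*{A2. Proofs in Section \ref{sec:two}}

\begin{proof}[Proof of Lemma \ref{lm:find}]
Let $J=\lceil\min\{\sqrt\tau,1/p\}\rceil$, with $1/0=\infty$. Note that $J^2\le4\tau$. One trial draws $j$ uniformly from $\{0,\dots,J-1\}$ and prepares $\ket\mu=\sum_i\sqrt{w_i/\tau}\,\ket i$. It then repeats $j$ times a query followed by the reflection about $\ket\mu$. Finally it measures the index, and queries that index classically with target $0$. The trial succeeds if the answer is 1. A skipped call answers 0, so a returned index is always correct.

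Suppose $f(x)\ne z$. Define $\omega\in(0,\pi/2]$ by $\sin^2\omega=\sum_{i:x_i=1}w_i/\tau$, so that $\omega^2\ge1/\tau$. For each $j$, all calls in the trial are executed with probability at least $(1-p)^J\ge(2/5)^{8/3}>1/12$. Here we used that $(1-p)^{1+1/p}$ is decreasing in $p$. Given that event, the trial succeeds with probability $\sin^2((2j+1)\omega)$. The average over $j$ is $1$ if $\omega=\pi/2$, and otherwise equals
\[
\frac1J\sum_{j=0}^{J-1}\sin^2((2j+1)\omega)=\frac12-\frac{\sin4J\omega}{4J\sin2\omega}.
\]
If $\omega\le\pi/(4J)$, all angles on the left are at most $\pi/2$, so the average is at least $4J^2\omega^2/\pi^2$. If $\omega\ge\pi/2-\pi/(4J)$, then $\sin4J\omega\le0$ and the average is at least $1/2$. In between, $\sin2\omega\ge1/J$ and the average is at least $1/4$. In every case it is at least $J^2/(16\tau)$.

Thus $O(\tau/J^2)$ trials suffice. They use $O(\tau/J)=O(\sqrt\tau+p\tau)$ queries.
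\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:lower}]
Run the algorithm on $0^n$, whether or not $0^n\in\mathcal D$. Faults have no effect on this run. Let $\phi_t$ be its state before query $t$, let $\phi_*$ be its final state, and let $z'$ be a most likely output. Put $u_i=\sum_t\|\Pi_i\phi_t\|^2$, so that $\sum_{i\ge1}u_i\le T$.

Fix $x\in\mathcal D$ with $f(x)\ne z'$. Let $P=\sum_{i:x_i=1}\Pi_i$ and $u(x)=\sum_{i:x_i=1}u_i=\sum_t\|P\phi_t\|^2$. Let $\bar\phi_*$ be the final state vector on $x$, averaged over patterns. Let $G$ project onto the outputs other than $f(x)$. The choice of $z'$ gives $\|G\phi_*\|^2\ge1/2$. Convexity and correctness give $\|G\bar\phi_*\|^2\le1/3$. Hence
\begin{equation}\label{eq:far}
\|\bar\phi_*-\phi_*\|\ge2^{-1/2}-3^{-1/2}>1/8 .
\end{equation}

By independence, each query multiplies the averaged vector by $I-2(1-p)P$. Let $e$ be its difference from $\phi_t$ just before query $t$. After the query, the difference is
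\[
e'=(I-P)e+(2p-1)Pe-2(1-p)P\phi_t .
\]
The unitaries preserve its norm, which is initially zero.

First, $\|e'\|\le\|e\|+2\|P\phi_t\|$. By (\ref{eq:far}) and the Cauchy--Schwarz inequality, $1/8\le2\sqrt{Tu(x)}$. So $z'$ and the weights $256\,Tu_i$ are feasible in (\ref{eq:tau}), and $\tau\le256\,T^2$.

Second, let $p>0$. Since $(2p-1)^2+4p(1-p)=1$, the Cauchy--Schwarz inequality gives
\[
\|(2p-1)Pe-2(1-p)P\phi_t\|^2\le\|Pe\|^2+\frac{1-p}{p}\|P\phi_t\|^2 .
\]
Thus $\|e'\|^2\le\|e\|^2+\frac{1-p}p\|P\phi_t\|^2$, and (\ref{eq:far}) yields $1/64\le\frac{1-p}{p}u(x)$. The weights $64\frac{1-p}pu_i$ are therefore feasible, which proves the second inequality. It is trivial for $p=0$.

Third, a noiseless algorithm can draw the pattern itself and make only the executed calls. It gives up if there are more than $20(1-p)T$ of them. By Markov's inequality its error is at most $1/3+1/20<1/2$. A constant number of repetitions restores error $1/3$.
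\end{proof}

\begin{proof}[Proof of Proposition \ref{pn:main}]
The lower bound follows from the last two inequalities of Lemma \ref{lm:lower}.

For the upper bound, first let $p\le3/5$. Run the algorithm of Lemma \ref{lm:find}, and output $z$ if it returns ``none''. Otherwise take a noiseless algorithm for $f$ with error $0.01$ and $q=O(Q(f))$ queries. Simulate it by Proposition \ref{pn:robust} with $\alpha=1/5$, $\delta=1/20$ and the reference just found.

The simulation uses $T=O(Q(f))$ fresh calls, and $T\ge625$ by Proposition \ref{pn:clock}. The number executed has mean at least $2T/5$ and variance at most $T/4$. By Chebyshev's inequality, (A2) fails with probability at most $25/(4T)\le0.01$. The total error is at most $0.01+0.01+0.01+0.05<1/3$. The number of queries is $O(Q(f)+\sqrt\tau+p\tau)$. This is $O(Q(f)+p\tau)$, because Lemma \ref{lm:lower} at fault rate $0$ gives $\sqrt\tau\le16\,Q(f)$.

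Now let $p>3/5$ and $k=\lceil1/(1-p)\rceil$. Since $O_x^2=I$, a block of $k$ consecutive calls acts as one faulty call with rate
\[
p'=\frac{1+(2p-1)^k}{2}\le\frac{1+e^{-2}}2<\frac35 .
\]
Different blocks are independent. The previous case therefore gives
\[
Q_p(f)\le k\,Q_{p'}(f)=O\!\left(\frac{Q(f)+\tau}{1-p}\right),
\]
which is the required bound because $p>3/5$.
\end{proof}

\end{document}
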